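# Cross Z-complementary pairs of every length, within a factor $2^{O(\log^* N)}$ of perfect

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cross Z-complementary pair of length $N$ has zone width $Z\le N/2$. Liu, Yang, Guan and Xiao attained this bound with binary pairs when $N=2^{\alpha+1}10^\beta26^\gamma$, and later constructions give wide zones on other sparse sets of lengths. We prove that $Z\ge N/2^{O(\log^*N)}$ is attainable with binary pairs for every even $N$, and with quaternary pairs for every $N\ge2$. The main step is a construction of binary complete complementary codes of every length $n$ and size $2^{O(\log^*n)}$. This also gives Hadamard matrices of order $2^tn$ with $t=O(\log^*n)$.

## 1. Introduction

Logarithms are to base 2, and $\log^*x$ is the number of times $\log$ must be applied to $x$ to reach a value at most 1. We write $f\ll g$ for $f=O(g)$.

For finite sequences extended by zeros, put $\rho(a,b)(\tau)=\sum_j a_j\overline{b_{j+\tau}}$ and $\rho(a)=\rho(a,a)$. Two sequences of length $N$ form an *$(N,Z)$ cross Z-complementary pair* (CZCP) if
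$$
\begin{aligned}
\rho(a)(\tau)+\rho(b)(\tau)&=0 &&\text{for } 1\le|\tau|\le Z\text{ and for }|\tau|\ge N-Z,\\
\rho(a,b)(\tau)+\rho(b,a)(\tau)&=0 &&\text{for }|\tau|\ge N-Z.
\end{aligned}
$$
Such a pair gives optimal spatial-modulation training over channels with up to $Z+1$ paths [1]. *Binary* sequences have entries $\pm1$, and *quaternary* sequences have entries $\pm1,\pm\mathrm i$. A *complementary set* is a list of sequences whose autocorrelations sum to zero at every nonzero shift.

### Previous results

**CZCPs.** Liu, Yang, Guan and Xiao [1] proved that $Z\le N/2$ and that binary CZCPs have even length. They constructed *perfect* binary pairs, with $Z=N/2$, for $N=2g$, where $g=2^\alpha10^\beta26^\gamma$ is a Golay number. They asked what is possible at other lengths.

Further families are due to Adhikary, Zhou, Yang and Fan [2], Zhang, Fan and Mesnager [3], and others; see [3, Table 3]. For example, $(56g,27g)$-CZCPs exist [3]. The families in that table, even after multiplication by Golay numbers, contain only $(\log X)^{O(1)}$ lengths up to $X$. For arbitrary lengths, Z-complementary pairs with small fixed zones are known [4]. I know of no published CZCP bound that holds for all even $N$ and grows with $N$.

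**Complementary sets and Hadamard matrices.** Digit expansions give complementary sets of every length $n$ with $O(\log n)$ sequences; see Du and Jiang [5]. Through Lemma 4 below, binary sets of this size give $Z\gg N/\log N$.

Seberry [6] proved that Hadamard matrices of order $2^tn$ exist with $t=O(\log n)$. Craigen [7] and others improved the constant, and [5] obtains $t=6\lfloor\frac1{40}\log n\rfloor+10$ for odd $n$.

The survey [8] reports a recent claim of Kolpakov that symmetric Hadamard matrices exist with $t\le2^{O(3^{\log^*n})}$. I have not seen that manuscript, so I cannot compare methods or exclude overlap with Section 3. The shape of the bound suggests complementary sets of size $2^{O(3^{\log^*n})}$, and perhaps an exponent $O(3^{\log^*n})$ without symmetry. Even granting both, the results below replace $3^{\log^*n}$ by $\log^*n$. Our Hadamard matrices are not claimed to be symmetric.

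### New results

In each statement, $C$ is an absolute constant.

**Theorem 1.** For every $N\ge2$ there is an $(N,Z)$-CZCP with
$$Z\ge \frac{N}{2^{C\log^*N}}.$$
It is binary if $N$ is even and quaternary if $N$ is odd.

Thus, at every admissible length, the ratio between the upper bound $N/2$ and the achieved zone grows more slowly than any fixed iterate of the logarithm.

For a matrix of real Laurent polynomials, write $F^*(z)=F(z^{-1})^{\mathsf T}$.

**Theorem 2.** For every $n\ge2$ there are a power of two $K\le2^{C\log^*n}$ and a $K\times K$ matrix $F(z)$, with all entries of the form $\sum_{j=0}^{n-1}\pm z^j$, such that $FF^*=KnI$.

Such a matrix is a binary *complete complementary code*. Each of its rows is a complementary set.

**Corollary 3.** For every $n\ge2$ and every integer $t\ge C\log^*n$, there is a Hadamard matrix of order $2^tn$.

These results are asymptotic, and the constants are large. They give no new perfect pairs, and they do not settle whether $Z\gg N$ is always possible. A bounded exponent in Corollary 3 is an open problem [9, Problem 13].

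The only nonelementary result we quote is the following standard consequence of Brun's sieve [10, Chapter 2].

**Sieve fact.** There is an absolute $\kappa\ge1$ with the following property. Let $y\ge2$, and remove at most $\min(2,p-1)$ residue classes modulo each prime $p\le y$. Then among any $\lceil y^\kappa\rceil$ consecutive integers, at least one remains.

## 2. From complementary sets to CZCPs

A vertical bar denotes concatenation. Part (a) below extends the concatenation used in [1].

**Lemma 4.** Let $M=\lfloor N/2\rfloor$ and $1\le n\le M$.

(a) Suppose that binary sequences $p,q$ of length $M$ have the same last $n$ entries, and that $\rho(p)(\tau)+\rho(q)(\tau)=0$ for $1\le\tau\le n$. Then there is an $(N,n)$-CZCP, binary for even $N$ and quaternary for odd $N$.

(b) Such $p,q$ exist if $n=\lfloor N/(4K)\rfloor$ and there is a binary complementary set of $K$ sequences of length $n$.

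*Proof.* (a) Let $v$ be the negative of the reversal of $q$. Then $\rho(v)=\rho(q)$. Indexing from zero, we also have $v_{\tau-1}=-p_{M-\tau}$ for $1\le\tau\le n$. Put
$$
(a,b)=\begin{cases}(\,p|v,\ \ p|{-v}\,)&N\text{ even},\\ (\,p|1|v,\ \ p|\mathrm i|{-v}\,)&N\text{ odd}.\end{cases}
$$
With $s=(a+b)/2$ and $d=(a-b)/2$,
$$\rho(a)+\rho(b)=2\rho(s)+2\rho(d),\qquad \rho(a,b)+\rho(b,a)=2\rho(s)-2\rho(d).$$
Each of $s,d$ is supported on $\lceil N/2\rceil\le N-n$ consecutive positions. So both expressions vanish for $|\tau|\ge N-n$.

Now let $1\le\tau\le n$. For even $N$, we have $\rho(s)(\tau)+\rho(d)(\tau)=\rho(p)(\tau)+\rho(q)(\tau)=0$. For odd $N$, the middle position contributes the extra term $\frac{1-\mathrm i}2(p_{M-\tau}+v_{\tau-1})$, which is zero. Negative shifts follow by conjugation.

(b) Let the set be $f_1,\dots,f_K$. Write $M=2Kn+2r+e$ with $0\le r<K$ and $e\in\{0,1\}$. List the sequences $f_j|1$ and $f_j|{-1}$ for $j\le r$, and two copies of $f_j$ for $j>r$. If $e=1$, put the sequence $(1)$ at the front.

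The resulting list $g_1,\dots,g_h$ is complementary and has total length $M$. Every member except possibly the first has length at least $n$.

Let $p$ be the concatenation of the $g_j$, and $q$ that of the $(-1)^{h-j}g_j$. Two positions at distance at most $n$ lie in the same block or in adjacent blocks. Contributions from adjacent blocks cancel between $p$ and $q$. Contributions within blocks sum to zero by complementarity. Finally, the last blocks of $p$ and $q$ agree. ∎

## 3. Kernels and the cost of an integer

We use signed permutation matrices as coefficients, following Craigen's idea of signed groups [7].

Colour an index set of size $2k$ with colours $0,1\in\mathbb Z/2$, each used $k$ times. A square $\{0,\pm1\}$-matrix on this index set is *balanced* if its four colour blocks are signed permutation matrices. Equivalently, each row has exactly one nonzero entry in the columns of each colour, and each column has exactly one nonzero entry in the rows of each colour.

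A *kernel* with finite support $S\subset\mathbb Z$ is a matrix $A(z)=\sum_{j\in S}A_jz^j$ such that all $A_j$ are balanced for the same colouring and
$$AA^*=2|S|I.$$
Since $A$ is square, also $A^*A=2|S|I$. The direct sum $A\oplus A$ is a kernel of twice the order.

The *cost* $c(n)$ is the least $t\ge0$ for which there is a kernel of order $2^{t+1}$ with support $\{0,\dots,n-1\}$.

**Lemma 5.** We have $c(1)=0$, and for all $m,n\ge1$,
$$c(2mn)\le\max\{c(m),c(n)\},\qquad c(m+2n)\le c(m)+c(n)+2.$$

The first inequality is the usual paraunitary product. The second adapts the device of disjoint symmetric supports from [7].

*Proof.* The matrix $H=\begin{pmatrix}1&1\\1&-1\end{pmatrix}$ shows that $c(1)=0$.

Let $E_0,E_1$ be the projections onto the colour classes, and put $D(z)=E_0+zE_1$. Then $DD^*=I$. If $U,V$ are balanced, so is $UE_jV$, because its blocks are $U_{aj}V_{jb}$.

Let $A,B$ be kernels of minimal order with supports $[0,m)$ and $[0,n)$.

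For the first inequality, equalize their orders by direct sums, order the indices by colour, and form
$$G=A(z)D(z^m)B(z^{2m}).$$
The coefficient of $z^{i+mj+2ml}$ is the balanced matrix $A_iE_jB_l$. These exponents run through $[0,2mn)$ once each, and $GG^*=4mnI$.

For the second inequality, keep the original orders and put
$$P=z^nA(z),\qquad Q=B(z)D(z^{m+n})(H\otimes I).$$
These are kernels with supports $S=[n,n+m)$ and $T=[0,n)\cup[m+n,m+2n)$. The supports partition $[0,m+2n)$, and each is invariant under $j\mapsto h-j$, where $h=m+2n-1$. So $\tilde P=z^hP^*$ and $\tilde Q=z^hQ^*$ are also kernels with supports $S$ and $T$. Define
$$
G=\begin{pmatrix}P\otimes I&I\otimes Q\\-I\otimes\tilde Q&\tilde P\otimes I\end{pmatrix}.
$$
The diagonal blocks of $GG^*$ equal $(2m+4n)I$. The upper right block is $-z^{-h}P\otimes Q+z^{-h}P\otimes Q=0$, and the lower left block is its adjoint.

The indices of $G$ are triples $(s,x,y)$, where $s\in\{0,1\}$, $x$ is an index of $P$, and $y$ is an index of $Q$. Give $(s,x,y)$ the sum of the colours of $x$ and $y$.

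For $j\in S$, the coefficient $G_j$ is block diagonal, with blocks $P_j\otimes I$ and $\tilde P_j\otimes I$. For $j\in T$, it is block antidiagonal, with blocks $I\otimes Q_j$ and $-I\otimes\tilde Q_j$. In both cases every row and column has exactly one nonzero entry of each colour. Thus $G$ is a kernel, of order $2^{c(m)+c(n)+3}$. ∎

In particular, $c(2n)\le c(n)$ and $c(2n+1)\le c(n)+2$, so every cost is finite. Put
$$W_t=\{2n:c(n)\le t\}.$$
Lemma 5 gives two rules.

* **Products.** $W_t$ contains 2 and is closed under multiplication. Its elements have cost at most $t$.
* **Sums.** If $x\ge1$ and $w\in W_t$, then $c(x+w)\le c(x)+t+2$.

From these rules we shall deduce the following.

**Theorem 6.** $c(n)=O(\log^*n)$ for $n\ge2$.

The proof first finds a dense set of integers of small cost (Section 4), then long progressions of them (Section 5), and finally reaches every integer (Section 6).

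Products accumulate factors of 2, so the lowest binary digits need separate treatment. Let $v_2$ denote the 2-adic valuation. For $k\ge1$ define
$$B_k=\Big\{2^k\prod_{j=1}^k(1+2^j)^{e_j}:e_j\in\{0,1\}\Big\}.$$

**Lemma 7.**

(a) We have $B_k\subset W_2\cap[1,2^{3k^2}]$ and $|B_k|=2^k$. Every integer of valuation $k$ is congruent modulo $2^{2k+1}$ to an element of $B_k$.

(b) For all integers $n$ and $s\ge2$, there is $x\equiv n\pmod{2^s}$ with $1\le x\le2^{5s^3}$ and $c(x)\le6\log^*s$.

*Proof.* (a) Both $2$ and $2(1+2^j)$ lie in $W_2$ and are at most $2^{j+2}$. This gives the inclusion. Multiplying an odd number by $1+2^j$ changes its binary digit in position $j$ and no lower digit. Hence the $2^k$ products $\prod_j(1+2^j)^{e_j}$ represent all $2^k$ odd classes modulo $2^{k+1}$. The remaining assertions follow.

(b) Start with $x\in\{1,2\}$ of the same parity as $n$, so that $c(x)=0$. Suppose that $n-x=2^ru$ with $u$ odd and $1\le r<s$.

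Set $p=1$. While $k=v_2(u-p)<s$, and for at most $r$ steps, choose $b\in B_k$ with
$$b\equiv up^{-1}-1\pmod{2^{2k+1}}$$
and replace $p$ by $p(1+b)$. Each step at least doubles $v_2(u-p)$. At the end, therefore, $v_2(u-p)\ge\min(s,2^r)$.

Each factor $2(1+b)$ lies in $W_4$ and is at most $2^{4s^2}$. Thus $w=2^rp$ lies in $W_4$ and is at most $2^{4s^3}$. Replacing $x$ by $x+w$ raises the cost by at most 6, and raises $v_2(n-x)$ from $r$ to at least $\min(s,2^r)$.

At most $\log^*s$ such rounds are needed. The final $x$ is at most $2+s2^{4s^3}\le2^{5s^3}$. ∎

## 4. Many integers have small cost

The next lemma passes from one scale to a far larger one at an additive cost of 4. We translate a set so that many of its elements have few prime factors outside a common divisor. Products of these elements then rarely coincide. The collision estimate is the one behind Gallagher's larger sieve [11].

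**Lemma 8.** Let $\ell$ exceed a suitable absolute constant, and let $0\le\varepsilon\le1/2$. Suppose that $A\subset[1,2^\ell]$ consists of at least $2^{(1-\varepsilon)\ell}$ integers, each of cost at most $t$. Then
$$|W_{t+4}\cap[1,2^L]|\ge2^{(1-\varepsilon-\ell^{-1/9})L}\qquad\text{for all real }L\in[\ell^2,\,2^{\ell^{1/8}}].$$

*Proof.* Put $k=\lfloor\ell^{1/4}\rfloor$, $B=B_k$ and $y=2^{k/2}$. For $a\in A$ and $b\in B$, we have $a+b\le2^{\ell+1}$ and $c(a+b)\le t+4$.

Let $q$ range over the prime powers $p^j\le2^{\ell+1}$ with $p\le y$, and put $\Lambda(q)=\log p$. These weights sum to at most $y(\ell+1)$.

For a set $S\subset[1,2^h]$ of integers, let $\pi_S(q)$ be the probability that two independent uniform elements of $S$ are congruent modulo $q$. Separating equal from unequal pairs gives
$$\sum_q\Lambda(q)\pi_S(q)\le h+\frac{y(\ell+1)}{|S|}.$$
For large $\ell$, this is at most $\ell+1$ when $S=A$, and at most $3\sqrt\ell+1$ when $S=B$.

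Let $\sigma(x)$ be the largest divisor of $x$ with no prime factor above $y$. For independent uniform $a\in A$ and $b\in B$, two applications of Cauchy–Schwarz give
$$
\mathbb E\log\sigma(a+b)=\sum_q\Lambda(q)\Pr(q\mid a+b)\le\sum_q\Lambda(q)\sqrt{\pi_A(q)\pi_B(q)}\le2\ell^{3/4}.
$$
By Markov's inequality, there is a $b$ such that $\sigma(a+b)\le2^{4\ell^{3/4}}$ for at least half of the $a\in A$. Hence $\sigma$ takes a constant value $\sigma_0$ on a set $G\subset A+b$ with
$$|G|\ge|A|\,2^{-4\ell^{3/4}-1}.$$
For $g\in G$, the integer $g/\sigma_0$ has at most $(\ell+1)/\log y\le3\ell^{3/4}$ prime factors, counted with multiplicity.

Let $r=\lfloor L/(\ell+2)\rfloor$. Every product $\prod_{j=1}^r(2g_j)$ with $g_j\in G$ lies in $W_{t+4}\cap[1,2^L]$. Given its value, the tuple $(g_j)$ is determined by assigning the prime factors of $\prod_j(g_j/\sigma_0)$ to $r$ places. So each value arises at most $r^{3r\ell^{3/4}}\le2^{3r\ell^{7/8}}$ times.

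The number of distinct values is therefore at least $2^{r\ell(1-\varepsilon-O(\ell^{-1/8}))}$. Since $(1-3/\ell)L\le r\ell\le L$, the lemma follows. ∎

**Proposition 9.** Fix $0<\varepsilon\le1/2$. For all large $X$, there is $t=O_\varepsilon(\log^*X)$ with $|W_t\cap[1,X]|\ge X^{1-\varepsilon}$.

*Proof.* Put $\ell_{j+1}=2^{\ell_j^{1/8}/2}$. Take the integer $\ell_1$ so large that Lemma 8 applies and
$$\ell_{j+1}\ge\ell_j^2,\qquad \ell_{j+2}\ge2^{\ell_j},\qquad \sum_j\ell_j^{-1/9}\le\varepsilon.$$
Start with all integers in $[1,2^{\ell_1}]$. Their costs are bounded by some $t_0=t_0(\varepsilon)$.

Apply Lemma 8 successively with $\ell=\ell_1,\ell_2,\dots$. The $j$th application gives
$$|W_{t_0+4j}\cap[1,2^L]|\ge 2^{(1-\sum_{i\le j}\ell_i^{-1/9})L}\qquad(\ell_j^2\le L\le\ell_{j+1}^2).$$
The case $L=\ell_{j+1}$ supplies the input for the next application. The value $L=\log X$ is covered with $j=O(\log^*X)$. ∎

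## 5. Long progressions of small cost

**Lemma 10.** Let $0<\varepsilon<1/20$, and let $S\subset[1,R]$ be a set of at least $R^{1-\varepsilon}$ integers. The set of sums $\sum_{j=1}^{27}s_js_j'$ with $s_j,s_j'\in S$ contains an arithmetic progression with $\gg R^{2-40\varepsilon}$ terms. The implied constant is absolute.

*Proof.* **Step 1: a well-spread subset.** By pigeonhole, there is an integer $s_0$ such that $S'=S\cap(s_0-S)$ has at least $R^{1-2\varepsilon}/2$ elements.

Choose a progression $Q=\{u+qx:0\le x<M\}$, with $q\ge1$, that maximizes $|S'\cap Q|/|Q|^{9/10}$. Maximality gives $u\in S'$. Comparison with $[1,R]$ gives $M^{1/10}\ge R^{1/10-2\varepsilon}/2$, so $M\gg R^{1-20\varepsilon}$.

Let $\mu$ be the uniform probability measure on $A=\{0\le x<M:u+qx\in S'\}$. Maximality also gives
$$\mu(P)\le(|P|/M)^{9/10}\quad\text{for every finite progression }P.\tag{1}$$

Put $u'=s_0-u$. For $x,y\in A$,
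$$(u+qx)(u+qy)+u(u'-qx)+u(u'-qy)=u^2+2uu'+q^2xy.$$
The left side is a sum of three products of elements of $S$. It therefore suffices to find a progression with $\gg M^2$ terms among the sums $\sum_{j=1}^9x_jy_j$ with $x_j,y_j\in A$.

**Step 2: a bilinear estimate.** This is an argument of double large sieve type. Write $e(\alpha)=e^{2\pi\mathrm i\alpha}$ and $\Phi(\alpha)=\mathbb E\,e(\alpha xy)$, where $x,y$ are independent with law $\mu$.

By Dirichlet's theorem, $\alpha=b/r+\beta$ with $\gcd(b,r)=1$, $1\le r\le M$ and $|\beta|\le1/(rM)$. Put $\lambda=\max(1,|\beta|M^2)$ and $h=r\lambda$, so that $h\le M$. We claim that
$$|\Phi(\alpha)|\ll h^{-1/3}.\tag{2}$$

Put $\Delta=M/(2\lambda)$. A residue class modulo $r$ meets an interval of length $\Delta$ in at most $2M/h$ points. By (1), the intersection has measure at most $\eta=2h^{-9/10}$.

Write $x=\Delta(k+\xi)$, where $k=k(x)$ is an integer in $[0,2\lambda)$ and $0\le\xi<1$. We have $|\beta\Delta y|\le1/2$ and
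$$e(\xi\beta\Delta y)=\sum_{j\ge0}\frac{(2\pi\mathrm i)^j}{j!}\,\xi^j(\beta\Delta y)^j.$$
It is thus enough to prove the bound (2) for
$$\Psi=\mathbb E\,f(x)g(y)\,e\big(bxy/r+\beta\Delta k(x)y\big),$$
uniformly in functions with $|f|,|g|\le1$.

Apply Cauchy–Schwarz in $x$, and group $x$ according to its residue $\nu$ modulo $r$ and the value of $k$. This gives
$$
\begin{aligned}
|\Psi|^2&\le\eta\sum_{\nu\bmod r}\ \sum_{0\le k<2\lambda}\big|\mathbb E_y\,g(y)e(b\nu y/r+\beta\Delta ky)\big|^2\\
&\le\eta r\,\mathbb E_{y,y'}\,\mathbf 1_{y\equiv y'\ (r)}\Big|\sum_{0\le k<2\lambda}e\big(\beta\Delta k(y-y')\big)\Big|.
\end{aligned}
$$
The last inner sum is $\ll\lambda/(1+|y-y'|/\Delta)$. This is trivial if $\lambda=1$. If $\lambda>1$, then $|\beta|\Delta=1/(2M)$, and it is the geometric series bound.

Splitting the range of $y'$ into intervals of length $\Delta$, we obtain
$$|\Psi|^2\ll\eta^2r\lambda\log(2\lambda)\ll h^{-4/5}\log(2h)\ll h^{-2/3}.$$
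This proves (2).

**Step 3: the progression.** For $V\ge1$, let $\mathfrak M(V)\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\alpha-b/r|\le V/(rM^2)$ with $r\le V$. Its measure is at most $2V^2/M^2$. Outside it we have $h>V$, so $|\Phi|\ll V^{-1/3}$. A dyadic decomposition gives
$$\int_{\alpha\notin\mathfrak M(V)}|\Phi|^9\ll\sum_{j\ge0}(2^jV)^{-3}\frac{(2^{j+1}V)^2}{M^2}\ll\frac1{VM^2}.$$
Fix an absolute integer $V$ for which this integral is at most $1/(40M^2)$.

Let
$$p(n)=\int_0^1\Phi(\alpha)^9e(-\alpha n)\,d\alpha.$$
This is the probability that $\sum_{j=1}^9x_jy_j=n$ for independent variables with law $\mu$. Some $n_0$ has $p(n_0)\ge1/(9M^2)$.

If $V!$ divides $m$, then $|e(\alpha m)-1|\le2\pi V|m|/M^2$ on $\mathfrak M(V)$. Hence
$$|p(n_0+m)-p(n_0)|\le\frac1{20M^2}+\frac{4\pi V^3|m|}{M^4}.$$
For $0\le m\le M^2/(300V^3)$, the right side is less than $1/(9M^2)$. So $p(n_0+m)>0$ for all multiples $m$ of $V!$ in this range, as required. ∎

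An *$(X,\delta)$-progression* is a set of integers $\{a+dx:0\le x\le Y\}\subset[1,X]$, where $d\ge1$ and $Y\ge X^{1-\delta}$ are integers. Necessarily $d\le X^\delta$. It is *primitive* if $\gcd(a,d)=1$.

**Corollary 11.** Fix $0<\delta<1$. For all large $X$, there is an $(X,\delta)$-progression whose elements have cost $O_\delta(\log^*X)$.

*Proof.* Take $R=(X/27)^{1/2}$ and $\varepsilon=\delta/40$. Apply Lemma 10 to the set $W_t\cap[1,R]$ from Proposition 9. The resulting progression lies in $[1,X]$ and has $\gg X^{1-\delta/2}$ terms. Each term is a sum of 27 elements of $W_t$, so its cost is at most $27(t+2)$. ∎

## 6. From progressions to all integers

We now combine progressions from about $\log\log X$ different scales. Adding one term per scale would cost too much. The next lemma multiplies across the scales and uses only four summands.

Put $\theta=1/(10\kappa)$ and $\delta_0=\theta/100$, with $\kappa$ from the sieve fact.

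**Lemma 12.** Suppose that a primitive $(R,\delta_0)$-progression $P(R)$ is given for every real $R\ge X_0$, where $X_0\ge2$. Then there is a constant $X_1$ with the following property.

For every $X\ge X_1$ there are scales $R_1,\dots,R_J$, with $X_0\le R_j\le X^{2^{1-j}}$, such that every even integer in $[5X/2,7X/2]$ is a sum of four integers of the form
$$u_0u_1\cdots u_J,\qquad 1\le u_0\le2X_1,\quad u_j\in P(R_j)\ \ (1\le j\le J).\tag{3}$$
In particular, $J\le1+\log\log X$.

*Proof.* Take $X_1$ large enough for the estimates below. We first prove a claim.

*Claim.* For every $X\ge2$ there are scales satisfying the stated bounds such that every integer $n\in[X,2X]$ with no prime factor at most $X^\theta$ is a sum of two **coprime** integers of the form (3).

If $X<X_1$, take $J=0$ and write $n=1+(n-1)$.

Otherwise put $R=X^{1-\theta/2}$ and write $P(R)=\{a+dx:0\le x\le Y\}$. Let $z=a+dY/2$ and $M=X/z$. Since $R^{1-\delta_0}/2\le z\le R$, we have $X^{\theta/2}\le M\le2X^{\theta/2+\delta_0}$. It follows that
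$$2M\le X^\theta,\qquad d\le M^{1/50},\qquad Y\ge RM^{-1/50},\qquad Y\ge X^{1/2}.\tag{4}$$
As $2\le M\le X^{1/2}$, we may assume by induction that the claim holds for $M$. The scales for $X$ are $R$, followed by those for $M$. They do not depend on $n$.

*Choosing a smaller integer.* Let $n$ be as in the claim. Both $n$ and $a$ are coprime to $d$, so the congruence $am\equiv n\pmod d$ defines a reduced residue class.

Since $n/z\in[M,2M]$, there is a subinterval of $[M,2M]$ of length $M^{1/2}$ containing $n/z$. It contains at least $M^{1/2}/d-1\ge\lceil M^{\theta\kappa}\rceil$ consecutive members of that class. Apply the sieve fact to their indices, removing one class for each prime $p\le M^\theta$ that does not divide $d$. We obtain $m\in[M,2M]$ with no prime factor at most $M^\theta$, such that
$$am\equiv n\pmod d,\qquad |m-n/z|\le M^{1/2}.$$
By induction, $m=U'+V'$, where $U',V'$ are coprime and of the form (3) for the scales of $M$.

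*Lifting the representation.* We seek integers $x,y\in[0,Y]$ with
$$U'(a+dx)+V'(a+dy)=n.$$
This is the equation $U'x+V'y=k$, where $k=(n-am)/d$ is an integer. By (4),
$$\Big|\frac km-\frac Y2\Big|=\frac{|n-mz|}{dm}\le RM^{-1/2}\le\frac Y{10}.$$
Since $U',V'$ are coprime, there is an integer solution with $|x_0-k/m|\le V'$. It also satisfies $|y_0-k/m|\le U'$.

Consider the solutions
$$(x,y)=(x_0+jV',\ y_0-jU'),\qquad 0\le j\le\lceil2/\theta\rceil.$$
All lie in $[0,Y]^2$, because $U',V'\le X^\theta$ and $Y\ge X^{1/2}$.

The integer $n$ has fewer than $2/\theta$ prime factors. Each exceeds $d$, $U'$, $V'$ and $\lceil2/\theta\rceil$. So each divides $U=U'(a+dx_0+jdV')$ for at most one of these values of $j$. Choose $j$ with $\gcd(U,n)=1$. Then $U$ and $n-U=V'(a+dy)$ are coprime and of the form (3). This proves the claim.

Finally, let $n\in[5X/2,7X/2]$ be even. The conditions $n_1,n-n_1\in[X,2X]$ define an interval of length at least $X/2$. Remove the classes $0$ and $n$ modulo each prime $p\le X^\theta$; for $p=2$ these coincide. By the sieve fact some $n_1$ remains. Apply the claim to $n_1$ and $n-n_1$. ∎

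### Proof of Theorem 6

We apply Lemma 12 twice.

**First application: primitive progressions of small cost.** Put $\delta=\delta_0/4$. For large $R$, write the progression from Corollary 11 as $g(R)P(R)$, where $P(R)$ is a primitive $(R,\delta)$-progression and $g(R)\le R^\delta$ is an integer.

Apply Lemma 12 to these $P(R)$, and put
$$G=2\prod_{j=1}^J2g(R_j)\le4X^{2\delta}\log X.$$
For each number of the form (3),
$$Gu_0u_1\cdots u_J=(2u_0)\prod_{j=1}^J\big(2g(R_j)u_j\big)\in W_t,\qquad t=O(\log^*X).$$
Here we used that $u_0$ is bounded. Hence $c(1+Gn)\le4(t+2)$ for every even $n\in[5X/2,7X/2]$.

These numbers $1+Gn$ form a progression with difference $2G$. They are congruent to 1 modulo $2G$, so the progression is primitive. It has at least $X/2-1$ terms, all at most $X'=X^{1+3\delta}$ when $X$ is large. Since $(X')^{1-\delta_0}\le X^{1-\delta}$, it is an $(X',\delta_0)$-progression.

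Thus, for every large $X'$, there is a primitive $(X',\delta_0)$-progression whose elements have cost $O(\log^*X')$.

**Second application: multiples of a small power of two.** Apply Lemma 12 to these new progressions. Now
$$2^{J+1}u_0u_1\cdots u_J\in W_t,\qquad t=O(\log^*X).$$
Taking $X=n/3$ and adding the four summands, we obtain
$$c(2^sn)=O(\log^*n)\qquad\text{for even }n\ge2\text{ and integers }s\ge2+\log\log n.\tag{5}$$
For bounded $n$, this follows instead from $c(2^sn)\le c(n)$.

**The lowest digits.** Let $N$ be large and put $s=2+\lceil\log\log N\rceil$. Lemma 7(b) gives $x\equiv N\pmod{2^{s+2}}$ with
$$c(x)=O(\log^*N),\qquad 1\le x\le2^{5(s+2)^3}<N.$$
Then $N=x+2\cdot2^sn$, where $n$ is even and $2\le n\le N$. By Lemma 5 and (5),
$$c(N)\le c(x)+c(2^sn)+2=O(\log^*N).$$
The finitely many remaining $N$ have finite cost. ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Put $k=2^{c(n)}$. Take a kernel $A$ of order $K=2k$ with support $[0,n)$, with its indices ordered by colour. Let $H_k$ be the Sylvester Hadamard matrix of order $k$, and set
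$$F=A\,(I_2\otimes H_k).$$
Every block of every coefficient of $F$ is a signed permutation matrix times $H_k$, so all its entries are $\pm1$. Also $FF^*=kAA^*=KnI$. Theorem 6 gives $K\le2^{C\log^*n}$. ∎

**Proof of Corollary 3.** Substitute the $n\times n$ cyclic shift matrix for $z$ in $F(z)$. The result is a $\pm1$ matrix $\mathcal H$ of order $Kn$ with $\mathcal H\mathcal H^{\mathsf T}=KnI$. Sylvester doubling gives all larger exponents. ∎

**Proof of Theorem 1.** Let $C$ be the constant in Theorem 2. Put $K=2^{\lceil C\log^*N\rceil}$ and $n=\lfloor N/(4K)\rfloor$.

Suppose first that $n\ge1$. There is a binary complementary set of exactly $K$ sequences of length $n$. This is trivial for $n=1$. For $n\ge2$, take a row of the matrix in Theorem 2 and repeat it as often as needed. Lemma 4 then gives a CZCP with $Z=n\ge N/(8K)$.

If $n=0$, let $p$ be the all-ones sequence of length $\lfloor N/2\rfloor$, and let $q$ be the alternating sequence of that length ending in $+1$. Lemma 4(a) gives a CZCP with $Z=1>N/(4K)$.

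In both cases $Z\ge N/(8K)$, and the theorem follows after enlarging $C$. ∎
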